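\documentclass[11pt,letterpaper]{article}
\usepackage[margin=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{booktabs,enumitem,microtype}
\usepackage[hidelinks]{hyperref}
\setlist[enumerate]{itemsep=3pt,topsep=5pt}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\OPT}{\operatorname{OPT}}
\newcommand{\E}{\mathbb E}
\newcommand{\cE}{\mathcal E}
\newcommand{\cR}{\mathcal R}
\newcommand{\cD}{\mathcal D}

\title{Facility Location with Outliers at the Approximation Threshold:\\
A Rounding Transfer and Two Tight Guarantees}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
In facility location with outliers, a solution opens facilities and serves a
required number of clients of its own choosing. We determine the approximation
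threshold of this problem for metric and for squared-metric costs. For every
fixed $\varepsilon>0$, we give deterministic polynomial-time algorithms with
factors $1.4630\ldots+\varepsilon$ and $2.0401\ldots+\varepsilon$ that meet the
quota exactly. The previous factors were $1.5186\ldots$ and $2.16995$. Unless
$\mathrm P=\mathrm{NP}$, neither constant can be lowered, even without outliers.

Both results come from a transfer theorem for randomized rounding processes.
It replaces the quota by a constant number of capped connection objectives and
rounds for all of them at once. A step that would change an objective too much
is taken more often and at reduced strength. This requires few extra
facilities and makes every objective concentrate.

The metric application uses the tapered iterative rounding recently developed
for $k$-median. The squared-metric application uses clustered sampling,
analyzed for partly served clients. All numerical inequalities are proved in
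the text.
\end{abstract}

\section{Introduction}
An instance of facility location with outliers specifies opening costs,
connection costs, and a quota $p$. A solution pays for the facilities it opens
and for connecting $p$ clients to them. When $p$ is the number of clients, this
is ordinary, or \emph{full-service}, facility location.

The approximability of the full-service problem is now understood. The metric
lower bound $1.463\ldots$ of Guha and Khuller~\cite{GK} is matched by OpenAI's
rounding for $k$-median~\cite{OAI}, as observed in~\cite{BGH2} and sharpened by
Hajiaghayi, Mahdian, and Mirrokni~\cite{HMM}. For squared metrics, Fernandes,
Meira, Miyazawa, and Pedrosa~\cite{FMMP} proved matching bounds of
$2.04\ldots$. With outliers, the best factors are $571/376$ and $2.16995$, due
to Luo~\cite{Luo}. Does the quota make either problem harder to approximate?

We show that it does not. There are two obstacles. First, the algorithms with
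outliers stop a greedy process when the quota is reached, whereas the optimal
full-service algorithms round a linear program and have no such stopping point.
Rounding naturally meets a quota in expectation. A distribution that serves
$50$ or $150$ clients with equal probability need not yield a good solution for
$100$, and for partial covering a black-box conversion must lose a constant
factor~\cite{Mestre}. Second, one rounding step can remove a constant fraction
of the fractional solution, so the number of served clients need not
concentrate.

Our contribution is a transfer theorem that overcomes both obstacles with an
arbitrarily small loss. Its input is a rounding process whose steps can be
executed at partial strength. Its output is a single solution that meets the
quota and keeps the opening and connection factors of the process.

\subsection{Results}
We use the models of~\cite{Luo}. There are $n$ clients, finitely many candidate
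facilities, and nonnegative rational costs $f_i$ and $c_{ij}$. In the metric
model, the $c_{ij}$ are distances in a metric space containing all facilities
and clients. In the squared-metric model,
$\sqrt{c_{ij}}\le\sqrt{c_{ij'}}+\sqrt{c_{i'j'}}+\sqrt{c_{i'j}}$ for all
facilities $i,i'$ and clients $j,j'$. Define $\alpha_1=1.4630\ldots$ and
$\alpha_2=2.0401\ldots$ by
\[
 \alpha_1=1+2e^{-\alpha_1},\qquad \alpha_2=1+8e^{-\alpha_2}.
\]

\begin{theorem}[Two tight exact-quota guarantees]\label{thm:results}
For every fixed $\varepsilon>0$, deterministic polynomial-time algorithms
serving exactly $p$ clients achieve
\begin{enumerate}
\item factor $\alpha_1+\varepsilon$ for metric facility location with outliers;
\item factor $\alpha_2+\varepsilon$ for squared-metric facility location with
outliers.
\end{enumerate}
The same factors hold when the clients are partitioned into a fixed number of
classes, each with its own quota.
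\end{theorem}

\begin{table}[t]
\centering
\begin{tabular}{@{}lccc@{}}
\toprule
Model & Luo~\cite{Luo} & This paper & Hardness\\
\midrule
Metric & $1.5186\ldots$ & $1.4630\ldots+\varepsilon$ & $1.4630\ldots$~\cite{GK,Vygen}\\
Squared metric & $2.16995$ & $2.0401\ldots+\varepsilon$ & $2.0401\ldots$~\cite{FMMP}\\
\bottomrule
\end{tabular}
\caption{Approximation factors with an exact quota and arbitrary opening costs.}
\label{tab:results}
\end{table}

Unless $\mathrm P=\mathrm{NP}$, the case $p=n$ has no approximation factor below
$\alpha_1$ in the first model~\cite{GK,Vygen} or below $\alpha_2$ in the
second~\cite{FMMP}. Theorem~\ref{thm:results} therefore determines both
thresholds; see Table~\ref{tab:results}. The exponent of the running time
depends on $\varepsilon$, and we leave open whether $\varepsilon$ can be
removed. We do not improve Luo's factor $1.853$ for a third model, in which
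connections are restricted by priorities.

\subsection{The transfer mechanism}
Write $c(j,S)=\min_{i\in S}c_{ij}$, and let $C_p(S)$ be the sum of the $p$
smallest of these values. The transfer has three parts.

\paragraph{Replace the quota by capped objectives.}
The service cost is a maximum over a price $\lambda$:
\begin{equation}\label{eq:max}
 C_p(S)=\max_{\lambda\ge0}\Bigl[\lambda p-\sum_j(\lambda-c(j,S))_+\Bigr].
\end{equation}
Indeed, the bracket is concave in $\lambda$ and is largest at the $p$th
smallest value of $c(j,S)$. We set aside the clients that the fractional
solution serves almost fully and create a small surplus of service among the
others. It then suffices to control $\sum_j\min\{\lambda,c(j,S)\}$ for a
constant number of prices, provided that one set $S$ works for all of them.

\paragraph{Weaken the large steps.}
A rounding step opens a facility and erases some fractional opening mass. If
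its effect on an objective is large, we still open the facility, but perform
only a $\delta$ fraction of the erasure and take the step $1/\delta$ times as
often. The expected effect of the erasures does not increase, and every single
effect becomes small. Large steps are rare, so this opens only a constant
number of extra facilities in expectation. Guessing the most expensive
facilities of an optimum makes their cost negligible.

\paragraph{Control all objectives together.}
With small increments, all objectives stay near or below their initial values.
Choosing each step to minimize the sum of their squared excesses makes the
procedure deterministic.

\subsection{Related work and the resulting contribution}
\paragraph{Outliers.}
Charikar, Khuller, Mount, and Narasimhan~\cite{CKMN} gave a $3$-approximation
and introduced the guessing of expensive facilities. Jain et al.~\cite{JMMSV}
obtained factor $2$. Luo~\cite{Luo} extended cost scaling and greedy
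augmentation~\cite{CG,MYZ} to the objective $C_p$, using its supermodularity.
Our metric algorithm ends with his augmentation lemma. We supply it with an
initial solution whose opening and connection coefficients approach
$(1,1+2/e)$, in place of $(1.11,1.78)$.

\paragraph{Iterative rounding.}
Rounding by opening one facility and erasing nearby mass is due to Byrka et
al.~\cite{BGH1}. OpenAI~\cite{OAI} reached connection factor $1+2/e$ by tapering
the erasure with distance and proving a comparison inequality for a
time-dependent potential. Our metric erasure rule, the form of the potential,
and the drift calculation follow the presentation of that method in~\cite{HMM}.
We add partly served clients and steps of partial strength. We also modify the
potential and prove the corresponding variant of the comparison inequality.

Large erasures are an obstacle for $k$-median too. There, the fractional
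solution is first moved to a constant grid, and large steps are either
forced~\cite{BGH1,OAI} or split into smaller ones~\cite{BGH2}. Our weakening
adapts the splitting idea. It measures a step by its effect on the client
objectives and needs no grid. The rule for selecting steps is the method of
conditional expectations with Blackwell's potential~\cite{Blackwell}.

\paragraph{Squared-metric costs.}
The full-service algorithm of~\cite{FMMP} uses the clustered sampling of Chudak
and Shmoys~\cite{CS}, with the scaling and cluster order of Byrka and
Aardal~\cite{BA}. We use the same distribution. The additional requirement is a
bound for a partly served client in which its unserved fraction pays the price
$\lambda$ with coefficient one.

\paragraph{Organization.}
Section~\ref{sec:framework} proves the transfer theorem.
Sections~\ref{sec:metric} and~\ref{sec:squared} apply it to the two models.
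Appendix~\ref{app:comparison} proves the comparison inequality, and
Appendix~\ref{app:bits} treats finite precision.

\section{A transfer theorem for erasure schemes}\label{sec:framework}
Assume $1\le p\le n$. A \emph{fractional solution} satisfies
\begin{equation}\label{eq:lp}
 0\le x_{ij}\le y_i\le1,\qquad \sum_i x_{ij}\le1,\qquad \sum_{i,j}x_{ij}\ge p.
\end{equation}
Its costs are $f(y)=\sum_i f_iy_i$ and $c(x)=\sum_{i,j}c_{ij}x_{ij}$. For a
vector $z$ and a set $U$, write $z(U)=\sum_{i\in U}z_i$. Vector inequalities are
coordinatewise, and norms are Euclidean.

\paragraph{Layouts and demands.}
Split each facility into at most $n+1$ colocated copies, each with the original
opening cost, so that every client $j$ uses a set $F_j$ of whole copies of
positive mass. We call the result a \emph{layout} and treat copies as
facilities. In a layout, the total mass of an original facility may be as large
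as two. Put
\[
 x_j=y(F_j)\le1,\qquad C_j=\sum_{i\in F_j}y_ic_{ij},\qquad
 R_j=\max_{i\in F_j}c_{ij}.
\]
Client $j$ is \emph{full} if $x_j=1$. A \emph{demand} $\omega=(j,\lambda)$ is a
client with a price $\lambda\ge0$. Its cost under $S$ is
$\min\{\lambda,c(j,S)\}$, and its \emph{weight} is $W_\omega=C_j+\lambda x_j$.

\paragraph{Moves and potentials.}
Fix $A,B\in[1,3]$. An \emph{$(A,B)$-erasure scheme} takes a layout and a list of
demands. Its state includes an open set $O$, initially empty, and a residual
vector $z$, initially $Ay$. At each time $t\ge0$, a state offers polynomially
many \emph{moves} $m$, with rates $\pi_m>0$ of polynomially bounded sum. A move
names at most one facility and has erasure coefficients $q_{mi}\in[0,1]$.
Executing it at \emph{strength} $\delta\in(0,1]$ opens the named facility and
multiplies each $z_i$ by $1-\delta q_{mi}$. Each demand has a potential
$\phi_\omega$ that depends on the state and the time. We require the following,
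with absolute implied constants.
\begin{enumerate}[label=(S\arabic*)]
\item \emph{Balance.} If $z_i>0$, the moves naming $i$ have total rate $z_i$,
and $\sum_m\pi_mq_{mi}=1$. No move names a facility with $z_i=0$.
\item \emph{Drift.} There are numbers $D_{\omega m}$ such that executing $m$ at
any strength $\delta$ increases $\phi_\omega$ by at most $\delta D_{\omega m}$,
and
\[
 \partial_t\phi_\omega+\sum_m\pi_mD_{\omega m}\le0,\qquad
 \sum_m\pi_m|D_{\omega m}|=O(W_\omega).
\]
At a fixed state, $\partial_t\phi_\omega$ has magnitude $O(W_\omega)$ and is
$O(W_\omega)$-Lipschitz in $t$.
\item \emph{Endpoints.} Initially $\phi_\omega\le BC_j+\lambda(1-x_j)$. There is
a fixed set $U_j$ with $y(U_j)=O(x_j)$ such that always
$\min\{\lambda,c(j,O)\}\le\phi_\omega+\lambda z(U_j)$.
\item \emph{Completion.} In any reachable state, one can extend $O$ at cost at
most $f(z)$ to a set $S$ with $c(j,S)\le15R_j$ for every full client.
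\end{enumerate}
Moves, potentials, and the completion must be computable in polynomial time, in
the sense detailed in Appendix~\ref{app:bits}.

\begin{theorem}[Exact-quota transfer]\label{thm:transfer}
Suppose a cost model has an $(A,B)$-erasure scheme. For every $\varepsilon>0$
there are an integer $h$ and a deterministic polynomial-time algorithm with the
following guarantee. Given a fractional solution $(x,y)$ and a number
$L\ge f(y)+c(x)$ with $f_i\le L/h$ for all $i$, it returns $S$ such that
\[
 f(S)\le Af(y)+\varepsilon L,\qquad C_p(S)\le Bc(x)+\varepsilon L.
\]
\end{theorem}

We first round for several families of demands at once.

\begin{lemma}[Simultaneous rounding]\label{lem:simultaneous}
For every $K$ and $\varepsilon'>0$ there is $\theta>0$ with the following
property. Consider a layout, families of demands $\cD_1,\dots,\cD_K$, and $M>0$.
Suppose that $f(y)\le M$, that each family has total weight at most $M$, and
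that $f_i\le\theta^2M$ for all $i$. In deterministic polynomial time one can
find $S$ with $f(S)\le Af(y)+\varepsilon'M$, with $c(j,S)\le15R_j$ for every
full client, and with
\[
 \sum_{(j,\lambda)\in\cD_k}\min\{\lambda,c(j,S)\}
 \le\sum_{(j,\lambda)\in\cD_k}\bigl[BC_j+\lambda(1-x_j)\bigr]+\varepsilon'M
 \qquad(1\le k\le K).
\]
\end{lemma}
\begin{proof}
Implied constants here depend only on $K$. We run the scheme until a time
$T\ge1$. Each execution of a move $m$ pays the cost $f(m)$ of its named
facility, even if that facility is already open; put $f(m)=0$ if it names none.
Define $\Psi\in\mathbb R^{K+1}$ by
\[
 \Psi_0=(\text{payments so far})+f(z),\qquad
 \Psi_k=\sum_{\omega=(j,\lambda)\in\cD_k}
 \bigl[\phi_\omega+e^{t-T}\lambda z(U_j)\bigr].
\]
For a move $m$, let $D_m$ be the vector with coordinates
\[
 f(m)-\sum_if_iz_iq_{mi},\qquad
 \sum_{\omega=(j,\lambda)\in\cD_k}
 \Bigl[D_{\omega m}-e^{t-T}\lambda\sum_{i\in U_j}z_iq_{mi}\Bigr]
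 \quad(1\le k\le K).
\]
By (S1)--(S3), $\partial_t\Psi+\sum_m\pi_mD_m\le0$ and
$\sum_m\pi_m\|D_m\|=O(M)$.

\smallskip\noindent\emph{Weakening.}
Let $\delta_m$ be the largest number in $\{1,\frac12,\frac14,\dots\}$ with
$\delta_m\|D_m\|\le\theta M$, and put $\pi'_m=\pi_m/\delta_m$. Executing $m$ at
strength $\delta_m$ increases $\Psi$ by at most
\[
 D'_m=\delta_mD_m+(1-\delta_m)f(m)\,(1,0,\dots,0).
\]
If $\delta_m<1$, then $\pi'_m\le2\pi_m\|D_m\|/(\theta M)$. These moves therefore
have total new rate $O(1/\theta)$. Since $f(m)\le\theta^2M$,
\begin{equation}\label{eq:weak}
 \|D'_m\|\le2\theta M,\qquad \sum_m\pi'_m\|D'_m\|=O(M),\qquad
 \partial_t\Psi+\sum_m\pi'_mD'_m\le O(\theta M).
\end{equation}

\smallskip\noindent\emph{Choosing a step.}
Divide $[0,T]$ into polynomially many steps, short enough that every step
length $\Delta$ satisfies $\Delta\le\theta$ and $\Delta\sum_m\pi'_m\le1$ in
every state. Consider the following random step. Advance the clock by $\Delta$.
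Then execute each $m$ at strength $\delta_m$ with probability $\pi'_m\Delta$,
and do nothing with the remaining probability. Advancing the clock changes
$\Psi$ by $\Delta\,\partial_t\Psi+O(M\Delta^2)$, with the derivative taken at
the new time. By~\eqref{eq:weak}, the whole step increases $\Psi$ by at most a
random vector $G$ satisfying
\[
 \E G\le O(\theta M\Delta),\qquad \E\|G\|^2=O(\theta M^2\Delta).
\]
Let $X=(\Psi-\Psi^{\rm init})_+$ before the step, and let $X'$ be its value
afterwards. As long as $\|X\|\le M$,
\begin{equation}\label{eq:step}
 \E\|X'\|^2\le\E\|X+G\|^2\le\|X\|^2+O(\theta M^2\Delta).
\end{equation}
The algorithm tries doing nothing and every move at every possible strength,
and it selects the smallest $\|X'\|$. For sufficiently small $\theta T$,
induction gives $\|X\|^2=O(\theta T)M^2\le M^2$ throughout.

\smallskip\noindent\emph{Finishing.}
At time $T$, apply (S4). The resulting set costs at most $\Psi_0$. By (S3), the
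cost of $\cD_k$ is at most $\Psi_k$. Initially $\Psi_0=Af(y)$, and $\Psi_k$
exceeds the sum on the right of the claimed inequality by at most
$O(e^{-T}M)$. The total error is thus $O(e^{-T}+\sqrt{\theta T})M$. Choose $T$
large and then $\theta$ small.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:transfer}]
If $L=0$, open the support of $y$. Otherwise assume $\varepsilon\le1$ is
rational and put $\eta=\varepsilon/15$.

\smallskip\noindent\emph{Creating a surplus.}
Let $J_1$ consist of the clients with $\sum_ix_{ij}\ge1-\eta$, let $J_0$ consist
of the others, and put $p'=p-|J_1|$. Divide $y$ by $1-2\eta$. For $j\in J_1$,
keep the cheapest $1-2\eta$ units of its assignment and divide them by
$1-2\eta$. This client becomes full. At least $\eta$ units of cost at least
$R_j$ were discarded, so $\sum_{j\in J_1}R_j\le L/\eta$.

If $p'\le0$, discard $J_0$ and omit all references to it below. Otherwise its
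total assignment is at least $p'$. Multiply its assignments by a common factor,
at most $1+\eta$, to make the total exactly $(1+\eta)p'$. Each of its clients
still receives less than one unit. Form the layout, and let $C^1,C^0$ be the new
fractional connection costs of $J_1,J_0$. The new opening cost is at most
$(1+4\eta)f(y)$, and $C^1+C^0\le(1+4\eta)c(x)\le2L$.

\smallskip\noindent\emph{The families.}
One family is $\{(j,15R_j):j\in J_1\}$. For $1\le k\le N:=\lceil7/\eta^2\rceil$,
take also the family $\{(j,\lambda_k):j\in J_0\}$, where $\lambda_k=k\eta L/p'$.
All have weight at most $M=20L/\eta$. Apply Lemma~\ref{lem:simultaneous} with
$\varepsilon'=\eta^2/20$; taking $h\ge\theta^{-2}$ ensures its hypothesis on
opening costs. The additive error is $\eta L$.

\smallskip\noindent\emph{Meeting the quota.}
The caps on $J_1$ are not exceeded, so serving all of $J_1$ costs at most
$BC^1+\eta L$. For the remaining clients, put
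$g(\lambda)=\lambda p'-\sum_{j\in J_0}(\lambda-c(j,S))_+$. The guarantee for the
$k$th family rearranges to
\[
 g(\lambda_k)\le BC^0-\eta\lambda_kp'+\eta L.
\]
In particular, $g(\lambda_N)\le6L-7L+\eta L<0=g(0)$. By concavity, $g$ is
maximized in $[0,\lambda_N]$. Its slope is at most $p'$, so its maximum is at
most $BC^0+2\eta L$. By~\eqref{eq:max}, this maximum is the cost of the cheapest
$p'$ clients of $J_0$. Therefore
\[
 C_p(S)\le B(1+4\eta)c(x)+3\eta L,\qquad f(S)\le A(1+4\eta)f(y)+\eta L.
\]
Both errors are at most $15\eta L=\varepsilon L$.
\end{proof}

\paragraph{Removing the assumption on opening costs.}
Fix an optimum with opening cost $F^\star$ and connection cost $C^\star$.

\begin{corollary}\label{cor:seeds}
Suppose a cost model has an $(A,B)$-erasure scheme, with $A,B$ rational. For
fixed rational $\rho\in[1,3]$ and $\varepsilon>0$, one can find in deterministic
polynomial time a set $S$ with
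\[
 \rho f(S)+C_p(S)\le A\rho F^\star+BC^\star+\varepsilon\OPT.
\]
\end{corollary}
\begin{proof}
Take $h$ from Theorem~\ref{thm:transfer} with accuracy $\varepsilon/36$. Try all
sets of at most $h$ facilities as solutions. In addition, do the following for
every $h$-element set $H$. Delete the facilities outside $H$ that cost more than
the cheapest member of $H$, and make $H$ free. Minimize $A\rho f(y)+Bc(x)$
over~\eqref{eq:lp} with these costs, and put $L=f(H)+f(y)+c(x)$, where $f(H)$ is
the original cost. Every current opening cost is at most $L/h$, so the theorem
applies. Add $H$ to its output. Return the best of all these candidates.

If the optimum has at most $h$ facilities, it was tried. Otherwise consider the
branch in which $H$ consists of its $h$ most expensive facilities. The linear
program has value at most $A\rho(F^\star-f(H))+BC^\star$, and hence
$L\le9\OPT$. The rounding errors total at most $(\rho+1)\varepsilon L/36\le
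\varepsilon\OPT$, and paying for $H$ adds $\rho f(H)\le A\rho f(H)$.
\end{proof}

\paragraph{Several quotas.}
With a fixed number of disjoint client classes, give~\eqref{eq:lp} one quota
constraint per class, and replace $C_p$ by the sum of the classes' service
costs. In the proof of Theorem~\ref{thm:transfer}, create the surplus and the
families separately in each class, with $\eta$ divided by the number of classes.
The number of families remains constant. The theorem and its corollary then
hold unchanged.

\section{Metric facility location: tapered erasure at any strength}\label{sec:metric}
Let $d$ be the metric and put $\beta=1+2/e$. We construct a $(1,\beta)$-erasure
scheme and then balance its two factors by greedy augmentation.

\paragraph{The coefficient function.}
For $u\in[0,1]$, define
\[
 a_0(u)=3-2\int_0^1e^{-ux}\,dx,\qquad P(u)=\tfrac12a_0'(u)=\int_0^1xe^{-ux}\,dx.
\]
The function $a_0$ is concave and increases from $1$ to $\beta$, while $P$
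decreases from $1/2$ to $1-2/e$. Direct calculation gives
$(1+u)a_0+ua_0'=1+3u$. For $v\in[0,1]$, let
$\Gamma(v,u)=a_0(v)+a_0'(v)(u-v)-a_0(u)\ge0$ be the gap to the tangent at $v$.
Put
\[
 a(v,u)=a_0(u)+\xi\,\Gamma(v,u),\qquad
 \xi=\begin{cases}1,&u\le v,\\ 1/3,&u>v.\end{cases}
\]
The choice $\xi\equiv1$ gives the coefficient used in~\cite{HMM}; the smaller
value for $u>v$ is what we use in Appendix~\ref{app:comparison}.

Both $\Gamma$ and its gradient vanish on the diagonal, so $a$ has a Lipschitz
gradient. It is increasing and concave in $u$, with $1\le a\le2$,
$\partial_ua\le2P(v)\le1$, and $a(1,u)\le\beta$. Moreover,
\begin{equation}\label{eq:pde}
 1+3u-(1+u)a-u\,\partial_ua-v\,\partial_va=-2\xi P(v)(u-v)^2.
\end{equation}
To check this, observe that the left side is affine in $a$ and vanishes for
$a_0$. For the tangent it equals $-2P(v)(u-v)^2$, by the differential equation
of $a_0$ and its derivative.

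\paragraph{Moves.}
Ignore facilities of zero residual mass. Add a dummy point whose distance to
every other point exceeds all demand prices and four times the diameter. It has
permanent mass one, and opening it does nothing. At time $t$, put $v=e^{-t}$ and
$P=P(v)$. Each facility $h$, including the dummy, defines a move of rate $z_h$
that opens $h$.

The coefficients $q_{hi}$ are chosen separately for each real facility $i$. If
the mass $Z$ at distance zero from $i$ is at least one, put $r_i=0$, and put
$q_{hi}=1/Z$ at distance zero and $q_{hi}=0$ elsewhere. Otherwise choose $r_i>0$
so that
\begin{equation}\label{eq:kernel}
 q_{hi}=\min\Bigl\{1,\frac{(1-d(i,h)/r_i)_+}{P}\Bigr\}
 \qquad\text{satisfies}\qquad\sum_hz_hq_{hi}=1.
\end{equation}
Such a radius exists by continuity and the presence of the dummy. In both cases
the normalization holds, and
\begin{equation}\label{eq:taper}
 q_{hi}>0\ \Longrightarrow\ d(i,h)\le(1-Pq_{hi})r_i,\qquad
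 q_{hi}<1\ \Longrightarrow\ d(i,h)\ge(1-Pq_{hi})r_i.
\end{equation}

\paragraph{Potentials.}
A demand $(j,\lambda)$ tracks a set $U\subseteq F_j$, initially $F_j$. Write
$d_i=d(i,j)$ and
\[
 u=z(U),\qquad V=\sum_{i\in U}z_id_i,\qquad b=\min\{\lambda,c(j,O)\},\qquad
 \phi=a(v,u)V+(1-u)b.
\]
After move $h$, the demand either keeps $U$ or replaces it by
$\{i\in U:ad_i<d_h\}$, whichever gives the smaller potential. Here $a=a(v,u)$
is the value before the move.

The drift is controlled by the following variant of OpenAI's comparison
inequality~\cite[Theorem~4.1]{OAI}. It is proved in
Appendix~\ref{app:comparison}.

\begin{lemma}[Comparison inequality]\label{lem:comparison}
Let $u,v\in(0,1]$, $P=P(v)$, $a=a(v,u)$, and $Y=u\,\partial_ua(v,u)$. Let $i,l$
be independent samples from a finite probability space. Suppose that
$d_i,r_i\ge0$, $\E_id_i=1$, $s_i,q_{li}\in[0,1]$, and
\begin{equation}\label{eq:admissible}
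 (1-Pq_{li})r_i\le d_i+d_l\qquad\text{whenever }q_{li}<1.
\end{equation}
Put $\bar q_i=\E_lq_{li}$ and
\begin{align*}
 \cE=\E_i\Bigl[&(1-Ps_i)\bigl((1-\bar q_i)r_i-d_i-1\bigr)
 +\bar q_i\bigl((a-1)d_i+Y-s_iPu(d_i+1)\bigr)\\
 &-\E_l(1-q_{li})(d_l-ad_i)_+\Bigr].
\end{align*}
Then $u\cE\le2\xi P(u-v)^2$.
\end{lemma}

\begin{lemma}[The metric scheme]\label{lem:metric}
These moves and potentials form a $(1,\beta)$-erasure scheme.
\end{lemma}
\begin{proof}
Balance holds by construction. Initially $\phi\le\beta C_j+\lambda(1-x_j)$, and
always $b\le\phi+\lambda z(F_j)$. This gives (S3) with $U_j=F_j$.

\smallskip\noindent\emph{Completion.}
Let $j$ be full, and consider the first move $h$ that changes some $z_i$ with
$i\in F_j$. If $q_{li}=1$ for all $l\in F_j$, these facilities exhaust the
normalization, and so $h\in F_j$. Otherwise~\eqref{eq:taper} gives
$r_i\le2R_j/(1-P)\le4R_j$. In either case $h$ is a real facility within $5R_j$
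of $j$.

Now scan the full clients by nondecreasing $R_j$. If no facility is open within
$5R_j$ of $j$, open the cheapest member of $F_j$. The sets $F_j$ used in this
way still have residual mass one. They are disjoint, because meeting an earlier
set would put an open facility within $3R_j$. The added cost is therefore at
most $f(z)$, which proves (S4).

\smallskip\noindent\emph{One move at any strength.}
Write $a'=\partial_ua$, $b_h=\min\{b,d_h\}$,
$u_h=\sum_{i\in U}z_iq_{hi}$, and $V_h=\sum_{i\in U}z_iq_{hi}d_i$. If $U$ is kept
after executing $h$ at strength $\delta$, concavity bounds the new potential by
$(a-\delta a'u_h)(V-\delta V_h)+(1-u+\delta u_h)b_h$. As $\delta^2\le\delta$ and
$b_h\le b$, the increase is at most $\delta D_h^{\rm out}$, where
\[
 D_h^{\rm out}=u_hb_h-aV_h-a'u_h(V-V_h).
\]
We use this number in (S2) when $h\notin U$. When $h\in U$, we use
\[
 D_h^{\rm in}=d_h-\phi-\sum_{i\in U}z_i(1-q_{hi})(d_h-ad_i)_+.
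\]
To justify it, put $Q_h=\sum_{i\in U}z_iq_{hi}(d_h-ad_i)_+$, so that
$D_h^{\rm out}\le Q_h$. Keeping $U$ increases the potential by at most
$\delta Q_h$. Shrinking $U$ gives potential at most
$d_h-\sum_{i\in U}z_i(1-\delta q_{hi})(d_h-ad_i)_+$, because the coefficient $a$
does not increase and $b_h\le d_h$. This is an increase of at most
$D_h^{\rm in}-(1-\delta)Q_h$. The better choice is no worse than the average of
the two with weights $1-\delta$ and $\delta$, and that average is
$\delta D_h^{\rm in}$.

Since $|D_h^{\rm in}|\le d_h+\phi$ and
$|D_h^{\rm out}|\le\sum_{i\in U}z_iq_{hi}(b+2d_i+V)$, the rate-weighted sum of
the absolute values is at most $6V+2u\lambda\le6W_\omega$. The conditions on
$\partial_t\phi=-v\,\partial_va\,V$ follow from the regularity of $a$.

\smallskip\noindent\emph{Drift.}
If $u=0$, every term vanishes. Otherwise sample $i,l\in U$ with probabilities
$z_i/u$, and put $\bar q_i=\E_lq_{li}$. Then
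$\sum_{h\notin U}z_hq_{hi}=1-u\bar q_i$. Choose $s_i\in[0,1]$ with
$\sum_{h\notin U}z_hq_{hi}^2=s_i(1-u\bar q_i)$. By~\eqref{eq:taper},
condition~\eqref{eq:admissible} holds, and
\begin{align*}
 \sum_{h\notin U}z_hq_{hi}b_h
 &\le(1-u\bar q_i)\min\{b,\ d_i+(1-Ps_i)r_i\}\\
 &\le(1-u)b+u(1-\bar q_i)\bigl(d_i+(1-Ps_i)r_i\bigr).
\end{align*}
From $2q_{hi}q_{hl}\le q_{hi}^2+q_{hl}^2$ and $a'\le2P$ we also get
$a'u_hV_h\le P\sum_{i\in U}z_iq_{hi}^2(V+ud_i)$. Consequently,
\begin{align*}
 \sum_{h\notin U}z_hD_h^{\rm out}\le{}&u(1-u)b
 +u^2\,\E_i\bigl[(1-\bar q_i)(d_i+(1-Ps_i)r_i)\bigr]\\
 &+u\,\E_i\bigl[(1-u\bar q_i)\bigl(Ps_i(V+ud_i)-ad_i-a'V\bigr)\bigr],\\
 \sum_{h\in U}z_hD_h^{\rm in}={}&V-uaV-u(1-u)b
 -u^2\,\E_{i,l}(1-q_{li})(d_l-ad_i)_+.
\end{align*}
The terms containing $b$ cancel. If $V=0$, then~\eqref{eq:admissible} gives
$(1-\bar q_i)r_i=0$, and nothing else remains. If $V>0$, rescale distances so
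that $\E_id_i=1$, that is, $V=u$. Substitute
$Ps_i(d_i+1)=(d_i+1)-(1-Ps_i)(d_i+1)$ and collect terms. The two displayed
bounds sum to
\[
 V\bigl[1+3u-(1+u)a-ua'\bigr]+uV\cE.
\]
After adding $\partial_t\phi$, equation~\eqref{eq:pde} turns this into
$V[u\cE-2\xi P(u-v)^2]$. This is nonpositive by Lemma~\ref{lem:comparison}.
\end{proof}

\paragraph{Balancing the two factors.}
Greedy augmentation first opens all free facilities. It then repeatedly opens a
facility maximizing $(C_p(S)-C_p(S\cup\{i\}))/f_i$, as long as this ratio
exceeds one. We use the following result.

\begin{lemma}[{Luo~\cite[Lemma~C.4]{Luo}}]\label{lem:greedy}
Let $A',B',\rho\ge1$, and let $S_0$ be a nonempty set with
$\rho f(S_0)+C_p(S_0)\le A'\rho F^\star+B'C^\star$. Greedy augmentation from
$S_0$ returns a solution of cost at most
\[
 (A'+\ln\rho)F^\star+\Bigl(1+\frac{B'-1}{\rho}\Bigr)C^\star.
\]
\end{lemma}
The same bound holds for any nonincreasing supermodular service
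cost~\cite[proof of Theorem~2.1]{Luo}. Sums preserve these properties, so it
applies with several quotas as well.

\begin{theorem}\label{thm:metric}
For every fixed $\varepsilon>0$, metric facility location with outliers has a
deterministic polynomial-time $(\alpha_1+\varepsilon)$-approximation.
\end{theorem}
\begin{proof}
Choose rationals $B\in[\beta,\beta+\varepsilon]$ and $\rho$ within $\varepsilon$
of $e^{\alpha_1-1}$. Lemma~\ref{lem:metric} and Corollary~\ref{cor:seeds} give
the hypothesis of Lemma~\ref{lem:greedy} with $A'=1+\varepsilon$ and
$B'=\beta+2\varepsilon$. Its two coefficients are within $O(\varepsilon)$ of
$\alpha_1$ and of $1+(2/e)e^{1-\alpha_1}=\alpha_1$. Rescale $\varepsilon$, and
serve the cheapest $p$ clients.
\end{proof}

\section{Squared-metric facility location: sampling with partial service}\label{sec:squared}
The squared-metric scheme needs neither a taper nor a final augmentation. By
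Cauchy--Schwarz, the costs satisfy
\begin{equation}\label{eq:three}
 c_{ij}\le3(c_{ij'}+c_{i'j'}+c_{i'j}).
\end{equation}
Fix a rational $\gamma\in[\alpha_2,3]$ and start from $z=\gamma y$.

\paragraph{Clusters.}
Call $j$ \emph{large} if $\gamma x_j\ge1$. For such a client, let
$N_j\subseteq F_j$ be its cheapest unit of initial $z$-mass, splitting copies
further as needed. Put $r_j=\max_{i\in N_j}c_{ij}$ and
$V_j=\sum_{i\in N_j}\gamma y_ic_{ij}$. Scan the large clients by nondecreasing
$r_j+V_j$. Make $j$ a \emph{center} if $N_j$ is disjoint from the sets of all
earlier centers. Every large client $j$ then has a center $j^*$, possibly
itself, with
\[
 N_j\cap N_{j^*}\ne\varnothing,\qquad r_{j^*}+V_{j^*}\le r_j+V_j.
\]
The centers' sets form groups of mass one. Each remaining copy forms its own
group, after splitting so that its mass is at most one.

\paragraph{Moves and potentials.}
A group $G$ offers, for each $i\in G$, a move of rate $z_i$ that opens $i$. It
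also offers a move of rate $1-z(G)$ that opens nothing. Moves of rate zero are
omitted. All these moves have erasure coefficient one on $G$ and zero elsewhere.

Let $S_z$ be the random set obtained by choosing at most one facility from each
group, independently, with $i$ chosen with probability $z_i$. Put
$U_j=F_j\cup N_{j^*}$ for large $j$, and $U_j=F_j$ otherwise. The potential of a
demand $(j,\lambda)$ is
\[
 \phi=\E\min\bigl\{\lambda,\ c(j,(O\cup S_z)\cap U_j)\bigr\}.
\]

\begin{lemma}[Partly served clients]\label{lem:partial}
Initially, $\phi\le\gamma C_j+\lambda(1-x_j)$.
\end{lemma}
\begin{proof}
Put $Z=\gamma x_j$ and $\mu(s)=z(\{i\in F_j:c_{ij}\le s\})$, so that
$\int_0^\infty(Z-\mu)\,ds=\gamma C_j$. If $j$ is not large, put $H\equiv1$.
Otherwise abbreviate the data of $j$ by $r,V$ and those of $j^*$ by
$N^*,r^*,V^*$. Let $X$ be the cost of connecting $j$ to the facility sampled
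from $N^*$. Put $I=F_j\cap N^*$, $g(s)=z(\{i\in I:c_{ij}\le s\})$, and
\[
 H(s)=e^{g(s)}\Pr[X>s]\le e^{g(s)}(1-g(s))\le1.
\]
By independence, the probability that no sampled member of $U_j$ has cost at
most $s$ is at most $e^{-\mu(s)}H(s)$. Let $\chi(Z)=e^{-Z}-1+Z/\gamma$.
Integrating over $[0,\lambda]$ and using $0\le e^{-Z}-\chi_+\le1-x_j$ gives
\begin{equation}\label{eq:layers}
 \phi\le\int_0^\infty(e^{-\mu}-e^{-Z})\,ds+\chi_+\int_0^\infty H\,ds
 +\lambda(1-x_j),
\end{equation}
where the middle term is absent if $\chi\le0$. In that case we are done, since
$e^{-\mu}-e^{-Z}\le Z-\mu$. The function $\chi$ is convex, vanishes at zero, is
negative at $3/2$, and equals $e^{-\gamma}$ at $\gamma$. We may thus assume
$Z>3/2$ and $0<\chi\le e^{-\gamma}<0.131$. In particular, $j$ is large.

\smallskip\noindent\emph{The cost through the center.}
Put $E=\sum_{i\in F_j}z_i(c_{ij}-r)_+$. We claim that
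\begin{equation}\label{eq:backup}
 \int_0^\infty H\,ds\le3(r+r^*+V^*)+3(e-1)E\le3(2r+V)+5.16\,E.
\end{equation}
If some $i\in I$ has $c_{ij}+c_{ij^*}\le r+V^*$, then~\eqref{eq:three} gives
$X\le3(r+V^*+r^*)$, and the claim follows. Otherwise every $i\in I$ has
$c_{ij^*}\ge V^*-\kappa_i$, where $\kappa_i=\min\{(c_{ij}-r)_+,V^*\}$. Put
$g=z(I)\in(0,1]$ and $E'=\sum_{i\in I}z_i\kappa_i\le gV^*$. Then
$\sum_{i\in N^*\setminus I}z_ic_{ij^*}\le(1-g)V^*+E'$.

Routing through $N_j\cap N^*$ gives $c_{ij}\le b+3c_{ij^*}$ for all $i\in N^*$,
where $b=3(r+r^*)$. With $E''=\sum_{i\in I}z_i(c_{ij}-b)_+$, it follows that
\[
 \int_0^\infty H\,ds\le b+e^g\,\E(X-b)_+
 \le b+3e^g\bigl((1-g)V^*+E'\bigr)+eE''.
\]
Since $(1-g)e^g\le1$ and $V^*\ge E'/g$,
\[
 e^g\bigl((1-g)V^*+E'\bigr)\le V^*+\frac{e^g-1}{g}E'\le V^*+(e-1)E'.
\]
Finally $E'+E''\le E$, because $b\ge r+V^*$. This proves~\eqref{eq:backup}.

\smallskip\noindent\emph{Comparing the integrands.}
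We have $3(2r+V)=\int_0^r(9-3\mu)\,ds$ and $E=\int_r^\infty(Z-\mu)\,ds$.
Substitute~\eqref{eq:backup} into~\eqref{eq:layers}. It remains to bound the
combined integrand by $Z-\mu$.

For $s\ge r$ we have $\mu\ge1$. The average of $e^{-x}$ over $[\mu,Z]$ is then
at most its average over $[1,3/2]$, which is less than $0.29$. The bound follows
from $0.29+5.16\cdot0.131<1$. For $s<r$ we have $0\le\mu\le1$, and we need
\[
 e^{-\mu}-e^{-Z}+\chi(Z)(9-3\mu)-(Z-\mu)\le0.
\]
The left side is convex in each of $\mu$ and $Z$ separately. It is negative at
$Z=3/2$, where $\chi<0$. At $Z=\gamma$, its values for $\mu=0$ and $\mu=1$ are
$1+8e^{-\gamma}-\gamma\le0$ and $1+e^{-1}+5e^{-\gamma}-\gamma<0$.
\end{proof}

\begin{theorem}\label{thm:squared}
For every fixed $\varepsilon>0$, squared-metric facility location with outliers
has a deterministic polynomial-time $(\alpha_2+\varepsilon)$-approximation.
\end{theorem}
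\begin{proof}
We verify that the construction is a $(\gamma,\gamma)$-erasure scheme. Balance
is immediate. Lemma~\ref{lem:partial} gives the first part of (S3). The second
holds because $S_z$ meets $U_j$ with probability at most $z(U_j)$, and
$y(U_j)\le2x_j$.

For (S2), let $D_{\omega m}$ be the change in $\phi$ at full strength. The moves
of a group $G$ enumerate its sampling outcomes with their probabilities, so
their weighted changes sum to zero. All outcomes outside $U_j$ have the same
effect. The weighted absolute changes therefore sum to at most
$2\lambda z(G\cap U_j)$, and to $O(\lambda x_j)$ over all groups. The potential
is affine in the masses of one group and nonincreasing in $O$. Hence strength
$\delta$ increases it by at most $\delta D_{\omega m}$.

For (S4), the first move of a center's group opens one of its facilities. Open
the cheapest facility of each center's group that has not moved. This costs at
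most $f(z)$. Since $r_{j^*}\le2r_j$, every full client then has cost at most
$3(r_j+2r_{j^*})\le15R_j$.

Apply Corollary~\ref{cor:seeds} with $\rho=1$ and
$\gamma\le\alpha_2+\varepsilon$, and rescale $\varepsilon$.
\end{proof}

Theorems~\ref{thm:metric} and~\ref{thm:squared}, with the observations on
several quotas, prove Theorem~\ref{thm:results}.

\appendix
\section{A finite proof of the comparison inequality}\label{app:comparison}
We prove Lemma~\ref{lem:comparison} by bounding the contribution, or \emph{row},
of each index $i$. Rows with large $d_i$ can be positive when some other indices
have small distances. The rows of those indices are negative and pay for most of
this. Transferring between rows is also the idea of the proof in~\cite{OAI}.
All decimal constants below are exact.

\subsection{Parameters}
Put $P_1=P(1)=0.26424\ldots$, $k=a_0(u)-1$, and
$\zeta=(P(v)-P(u))_+<0.236$. We keep the notation $P=P(v)$. The definition of
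$a$ gives
\[
 P\le P(u)+\zeta,\qquad uP\le Y\le\min\{u,\ 2uP(u)+\tfrac23u\zeta\},
 \qquad k\le\min\{u,1-P_1\}.
\]
The ratio $-P'(u)/P(u)$ is the mean of the density proportional to $xe^{-ux}$ on
$[0,1]$. It is largest at $u=0$, where it equals $2/3$. Thus $a_0+P(\cdot)$ is
increasing, with value $2$ at one. Also $(2u+\kappa)P(u)$ is increasing for each
$\kappa\in[0,1]$. It follows that
\begin{equation}\label{eq:params}
 k-1+P\le\zeta,\qquad
 Y+\kappa P\le(2+\kappa)P_1+(\tfrac23+\kappa)\zeta\quad(0\le\kappa\le1).
\end{equation}
Define
\[
 \tau=0.377+\tfrac23\zeta<1/\beta,\qquad \sigma=0.377-1.02\,\zeta,\qquad
 \nu=\E_l(1-\beta d_l)_+.
\]
Taking $\kappa=0$, $0.35$, and $1$ in~\eqref{eq:params} gives
\begin{equation}\label{eq:numbers}
 Y<0.69,\quad Y-P_1/\beta\le\tau,\quad 1-0.35P-Y\ge\sigma,\quad
 Y-1+P\le\tfrac53\zeta-\tfrac15.
\end{equation}
Convexity gives $P(u)\le(1-u)/2+0.27u$, and hence $(1+u)P(u)\le0.58$. Therefore
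\begin{equation}\label{eq:sone}
 1-P-Y+Pu\ge1-(1+u)P(u)-\zeta\ge\sigma.
\end{equation}

Fix a row and omit its index. Write $c=1-Ps$, $m=d+1$, and $Q=kd+Y$, and put
\[
 \cR=c\bigl((1-\bar q)r-m\bigr)+\bar q(Q-sPum)-\E_l(1-q_l)(d_l-\beta d)_+.
\]
Since $a=1+k+\xi\Gamma$ and $1+k\le\beta$, the original row is at most
$\cR+\xi\Gamma d$. Thus
\begin{equation}\label{eq:reduction}
 \cE\le\xi\Gamma+\E_i\cR_i.
\end{equation}
From $Q\le um$ we obtain $Q\le m$ and $Q-sPum\le cQ$. Finally,
\eqref{eq:params}, \eqref{eq:numbers}, and Cauchy--Schwarz give
\begin{equation}\label{eq:ell}
 \frac{(Q-(1-P)m)_+^2}{4P(1-P)m}\le
 \ell(d):=\frac{\zeta^2d+(\frac53\zeta-\frac15)_+^2}{4P(1-P)}.
\end{equation}

\subsection{Rows with \texorpdfstring{$d\ge1/\beta$}{large distance}}
We show that $\cR\le\ell(d)+\tau\nu$. Put $N=\E_l(Q-d-d_l)_+$. We have
$Q-d\le Y-P_1/\beta\le\tau$ and $\tau\beta\le1$, so $N\le\tau\nu$. As
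$Q-sPum\le cQ$ and $c\le1$, it suffices to prove
\begin{equation}\label{eq:far}
 (1-\bar q)r+\bar qQ-m\le\ell(d)+N.
\end{equation}
If $r\le m$, the left side is nonpositive. If $(1-P)r\ge Q$, then
\[
 (1-q_l)r+q_lQ-d-d_l\le(Q-d-d_l)_+
\]
for every $l$. This is immediate for $q_l=1$ and follows
from~\eqref{eq:admissible} for $q_l<1$. Averaging proves~\eqref{eq:far}.

In the remaining case, $r>m$ and $(1-P)r<Q$. Now
$(1-Pq_l)r\le\max\{d+d_l,Q\}$ for every $l$, so $\bar q\ge(r-m-N)/(Pr)$. Using
$0<r-Q<Pr$, we bound the left side of~\eqref{eq:far} by
\[
 r-m-\frac{(r-Q)(r-m-N)}{Pr}\le\frac{(r-m)(Q-(1-P)r)}{Pm}+N.
\]
The positive numbers $(1-P)(r-m)$ and $Q-(1-P)r$ sum to $Q-(1-P)m$. The
arithmetic--geometric mean inequality and~\eqref{eq:ell} complete the proof.

\subsection{Rows with \texorpdfstring{$d<1/\beta$}{small distance}}
We show that $\cR\le\ell(d)-\sigma(1-\beta d)$. The row is affine in $s$, so
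assume $s\in\{0,1\}$. Put $\psi(q)=q(1-P)/(1-Pq)$. By~\eqref{eq:admissible},
$(1-q_l)r\le(1-\psi(q_l))(d+d_l)$; this also holds for $q_l=1$. Hence
\begin{equation}\label{eq:near}
 -\cR\ge\E_l\bigl[c\psi(q_l)(d+d_l)-q_l(Q-sPum)+(1-q_l)(d_l-\beta d)_+\bigr].
\end{equation}
Let $\Lambda=1-0.35P$ if $s=0$, and $\Lambda=1-P$ if $s=1$. Then
$c\psi(q)+1-q\ge\Lambda$ on $[0,1]$. For $s=0$, the left side is
$1-Pq(1-q)/(1-Pq)$, and $q(1-q)\le0.35(1-q/2)$. For $s=1$, the difference of the
two sides is $P(1-q)^2/(1-Pq)$.

Fix $q=q_l$ and put $w=\min\{c\psi(q),\Lambda\}$, so that
$0\le\Lambda-w\le1-q$. The last term in~\eqref{eq:near} is at least
$(\Lambda-w)(d_l-\beta d)$. The bracket is therefore at least
$\Lambda(d_l-1)+G(d)$, where
\[
 G(d)=w+c\psi(q)d-q\bigl(kd+Y-sPu(d+1)\bigr)+(\Lambda-w)(1-\beta d).
\]
The term $\Lambda(d_l-1)$ has mean zero. Since $G$ is affine in $d$, we examine
its two endpoints.

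At $d=0$, equations~\eqref{eq:numbers} and~\eqref{eq:sone} give
$G\ge\Lambda-Y+sPu\ge\sigma$. At $d=1/\beta$, suppose first that $w=c\psi(q)$.
Then $G\ge c(\psi(q)m-qQ)$. The inequality $\psi(q)\ge q(1-P)(1+Pq)$ yields
\[
 qQ-\psi(q)m\le q(Q-(1-P)m)-q^2P(1-P)m\le\ell(1/\beta).
\]
If instead $w=\Lambda<c\psi(q)$, then $s=0$, and
$G\ge\Lambda m-Q\ge0.825\cdot1.576-1.12>0$. In both cases
$G(1/\beta)\ge-\ell(1/\beta)$. Interpolation now gives
\[
 G(d)\ge\sigma(1-\beta d)-\beta d\,\ell(1/\beta)\ge\sigma(1-\beta d)-\ell(d),
\]
as required.

\subsection{Summing the rows}
The event $d_i\ge1/\beta$ has probability at most $1-\nu$, and $\ell$ is affine.
The two row bounds give
\[
 \E_i\cR_i\le\ell(1)+\tau\nu(1-\nu)-\sigma\nu
 \le\ell(1)+\frac{(\tau-\sigma)^2}{4\tau}
 \le\ell(1)+\frac{2.86\,\zeta^2}{4\tau}.
\]
If $\zeta\le0.12$, then $4P(1-P)>0.77$ and $4\tau>1.5$. The bound is at most
$(1.30+1.91)\zeta^2$. If $\zeta>0.12$, then $P\ge P_1+\zeta$ gives
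$4P(1-P)>0.94$. Moreover, $\frac53\zeta-\frac15\le0.82\zeta$ and $4\tau>1.82$.
The bound is then at most $(1.78+1.58)\zeta^2$. By~\eqref{eq:reduction}, in all
cases
\begin{equation}\label{eq:total}
 \cE\le\xi\Gamma+\tfrac72\zeta^2.
\end{equation}

If $u\le v$, then $\zeta=0$ and $\xi=1$. Since $|a_0''|\le2/3$, we have
$\Gamma\le(u-v)^2/3\le2P(u-v)^2$, and the lemma follows.

If $u>v$, put $\Delta=u-v$. On $[v,u]$ we have $|a_0''|\le\frac43P$, so
$\Gamma\le\frac23P\Delta^2$. For $0\le x\le1$,
\[
 1-e^{-\Delta x}=2e^{-\Delta x/2}\sinh(\Delta x/2)\le1.043\,\Delta xe^{-\Delta x/2}.
\]
Apply Cauchy--Schwarz to $\zeta=\int_0^1xe^{-vx}(1-e^{-\Delta x})\,dx$. Because
$ue^{-ux}$ is increasing in $u\in[0,1]$, this gives
\[
 u\zeta^2\le1.088\,P\Delta^2\int_0^1x^3ue^{-ux}\,dx
 \le1.088\,(6-16/e)P\Delta^2\le\tfrac18P\Delta^2.
\]
Substituting in~\eqref{eq:total}, we obtain
$u\cE\le(\frac29+\frac7{16})P\Delta^2\le\frac23P\Delta^2=2\xi P(u-v)^2$. This
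completes the proof of Lemma~\ref{lem:comparison}.\qed

\section{Implementation and finite precision}\label{app:bits}
Lemma~\ref{lem:simultaneous} needs exact moves only at the ends of its time
steps, and it needs only approximate potentials. We explain how to obtain both
with polynomially many bits.

For the metric scheme, choose the positive grid times so that $P(e^{-t})$ is a
rational number of polynomial length, and let $T$ be the last grid time. The
derivative of $P$ is bounded away from zero on $[0,1]$, and the horizon is
bounded by a constant. Such a grid therefore exists for every
inverse-polynomial mesh, and its times can be computed to any prescribed
precision by bisection. For rational $P$ and $z$, equation~\eqref{eq:kernel} is
piecewise linear in $1/r_i$. Its solution and the coefficients $q_{hi}$ are thus
rationals of polynomial length. The squared-metric moves are rational and do not
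depend on time.

The algorithm does not compute the vectors $D_m$. Whenever $\delta_m<1$, we have
$\pi_m/\delta_m=O(1/\theta)$. It therefore suffices to try polynomially many
powers of $1/2$ as strengths. Metric potentials can be evaluated to additive
error $2^{-b}$ in time polynomial in $b$ and the input length, using the power
series of $a_0$. Squared-metric potentials can be evaluated exactly: the
probability that $S_z$ misses a set is a product over groups, and one sums over
the sorted connection costs.

After each move, round every changed coordinate of $z$ down to a multiple of
$2^{-b}$. Leave the other coordinates untouched, so that both completion
arguments remain valid. The potentials are Lipschitz in $z$, with a constant at
most exponential in the input length. The one-step estimates hold at every state
with $0\le z\le Ay$, so earlier rounding does not affect them. For polynomially
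large $b$, rounding the state, choosing tracked sets approximately, and
comparing candidate steps approximately add only $O(\theta M^2\Delta)$ to the
right side of~\eqref{eq:step}.

There are polynomially many time steps and guessed sets $H$ for fixed
$\varepsilon$. Solving~\eqref{eq:lp} and running greedy augmentation also take
polynomial time. Both algorithms are therefore polynomial in the binary length
of the input.

\end{document}
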